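# A proof of the soliton gas kinetic equation for the focusing NLS and KdV equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kinetic equation for dense soliton gases is the hydrodynamic limit of the focusing nonlinear Schrödinger equation. The theorem covers arbitrary $L^2$ solutions of finite density, for all times, provided the initial data have a local density of states with no condensed part. The density need not be small, and the solutions need not be random or reflectionless. For uniformly bounded solutions of KdV we prove that the initial density of states determines the density of states at all times, and that for uncondensed soliton gases it obeys El's equation. The proofs rest on the subharmonicity of the growth rate of the Lax transfer matrix between any two points of space-time.

## 1. Introduction

Write $z=\xi+i\eta$ for a point of the upper half-plane $\mathbb C^+$, and put
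$$g(z,w)=\log\Big|\frac{z-\bar w}{z-w}\Big|,\qquad G\mu(z)=\int g(z,w)\,d\mu(w),$$
so that $\Delta G\mu=-2\pi\mu$. Fix a $\sigma$-finite measure $\lambda$ on $\mathbb C^+$, such as area or arclength, and write $Gf=G(f\lambda)$. The kinetic equation for the density of states $u(z,x,t)$ is
$$u_t+(su)_x=0,\qquad s(z)=s_0(z)+\frac1\eta\int g(z,w)\,[s(z)-s(w)]\,u(w)\,d\lambda(w).\tag{1}$$
For focusing NLS, $s_0=-4\xi$. For KdV, $\lambda$ lives on $i\mathbb R_+$ and $s_0=4\eta^2$.

Zakharov [Z] proposed the dilute form of (1) in 1971. The dense form is due to El [E] and El–Kamchatnov [EK]. El and Tovbis [ET] derived it formally for NLS, together with the nonlinear dispersion relations
$$Gu+\sigma u=\eta,\qquad Gv+\sigma v=\eta s_0,\qquad v=su.\tag{2}$$
The case $\sigma=0$ is called a condensate. The basic open problem has been to prove that solutions of the wave equations obey (1).

### Previous results

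- Kuijlaars and Tovbis [KT] proved that (2) is solvable, with $u\ge0$, for compact spectra in $\mathbb C^+$. (Their normalization differs by a factor $\pi$.)
- Rigorous asymptotics are known for condensates and other coherent, locally finite-gap states [LL, KMM, GGJM, MP], and for one soliton crossing a condensate [GGJMM].
- Doyon [D] constructed soliton positions in KdV multisolitons under density assumptions. He leaves open both their propagation in time and the derivation of (1).
- Hydrodynamic limits of this type are known for hard rods [BDS] and the box-ball system [CS]. Aggarwal and Nicoletti [AN] recently proved one for the Toda lattice, with independent random data of sufficiently small density.
- Hübner and Doyon [HD] proved well-posedness of such equations under a contraction condition that excludes most soliton gases.

To my knowledge, (1) has not previously been derived for an uncondensed gas of positive density in any integrable PDE.

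### Results for NLS

If $\Psi$ solves $i\Psi_t+\Psi_{xx}+2|\Psi|^2\Psi=0$, then $\psi^\epsilon=\Psi(x/\epsilon,t/\epsilon)$ solves
$$i\epsilon\psi_t+\epsilon^2\psi_{xx}+2|\psi|^2\psi=0.\tag{3}$$
Finite density corresponds to $\|\psi^\epsilon\|_2=O(1)$ as $\epsilon\to0$ along a sequence. The Lax pair is
$$\epsilon\phi_x=\begin{pmatrix}-iz&\psi\\-\bar\psi&iz\end{pmatrix}\phi,\qquad 
\epsilon\phi_t=\begin{pmatrix}-2iz^2+i|\psi|^2&2z\psi+i\epsilon\psi_x\\-2z\bar\psi+i\epsilon\bar\psi_x&2iz^2-i|\psi|^2\end{pmatrix}\phi.\tag{4}$$
Put $\theta=zx+2z^2t$.

At time $t$, consider the first equation of (4) on a bounded interval $I=[x_1,x_2]$, with boundary conditions $\phi_2(x_1)=e^{i\alpha}\phi_1(x_1)$ and $\phi_2(x_2)=e^{i\beta}\phi_1(x_2)$. Let $\mu^\epsilon_{I,t}$ be $\epsilon$ times the counting measure of its eigenvalues in $\mathbb C^+$, averaged over the phases $\alpha,\beta$.

**Definition.** The sequence $\psi^\epsilon$ has *density of states* $u(z,x)$ at time $t$ if $\mu^\epsilon_{I,t}\to(\int_Iu\,dx)\lambda$ vaguely for every $I$. The density is *uncondensed* if $Gu<\eta$ holds $u\,d\lambda\,dx$-almost everywhere.

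We will see that every density of states satisfies $Gu\le\eta$. So "uncondensed" just means $\sigma>0$ in (2). No uniform lower bound on $\sigma$ is required.

A *weak solution* of (1) with data $u_0$ is a pair $u\ge0$, $s$ such that:

- $Gu\le\eta$, and $\int\eta(1+|z|^2)^{-1}(1+|s|)u\,d\lambda$ is locally integrable in $(x,t)$;
- for $\lambda$-a.e. $z$, the measure $u\,dx$ is vaguely continuous in $t$, equals $u_0\,dx$ at $t=0$, and satisfies $u_t+(su)_x=0$ in distributions;
- the second equation in (1) holds a.e. on $\{u>0\}$.

Given $u_0$, define $\ell$ and $N$ by
$$\ell(z,x)=\int_0^x(\eta-Gu_0(z,y))\,dy,\qquad N(z,\ell(z,x))=\int_0^xu_0(z,y)\,dy.\tag{5}$$

**Theorem 1.** *Let $\psi^\epsilon$ solve (3) with $\|\psi^\epsilon\|_2^2\le M$, and suppose it has an uncondensed density of states $u_0$ at time $0$.*

**(a)** *For each $(x,t)\in\mathbb R^2$, the equation*
$$\Lambda=\operatorname{Im}\theta-G[N(\cdot,\Lambda)]\tag{6}$$
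*has a locally bounded solution $\Lambda(\cdot,x,t)$, unique up to polar sets. At every time, $\psi^\epsilon$ has the uncondensed density of states $u=\partial_x[N(z,\Lambda)]$.*

**(b)** *With $s=-\Lambda_t/\Lambda_x$, this $u$ is a global weak solution of (1). Relations (2) hold a.e. on $\{u>0\}$, with $\sigma$ a function of $z$ and $\Lambda$ only.*

**(c)** *If $\lambda$ has bounded support, then $s$ is bounded there, and $u$ is the only weak solution with data $u_0$ and bounded velocity.*

**(d)** *If $\|\psi^\epsilon\|_2^2\to4\iint\eta u_0\,d\lambda\,dx$, then for every $t$,*
$$|\psi^\epsilon(x,t)|^2\rightharpoonup4\int\eta\,u(z,x,t)\,d\lambda(z)$$
*as measures in $x$. The hypothesis holds if, at $t=0$, the norms $\|\epsilon\psi_x^\epsilon\|_2$ and $\|\psi^\epsilon\|_4$ are bounded and the measures $|\psi^\epsilon|^2dx$ are tight.*

**(e)** *Suppose the $\psi^\epsilon$ are Schwartz in $x$. Let $\phi^\epsilon\ne0$ solve (4) at $z_\epsilon\to z\in\mathbb C^+$. If $\Lambda(z,x,t)=\ell(z,y)$, then*
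$$\epsilon\log\big(|\phi^\epsilon(x,t)|/|\phi^\epsilon(y,0)|\big)\to0.$$

In (e), $\Lambda$ is defined at each $z$ as the limit of its disc averages. That part says that the exponential profile of an eigenfunction is carried along the level curves of $\Lambda$. In this sense individual solitons travel with the effective velocity $s$. The spectrum in Theorem 1 may be two-dimensional, may be unbounded, and may reach the real axis.

The hypotheses hold for the two usual ways of preparing a gas.

**Theorem 2.** *The hypotheses of Theorem 1, including that of (d), hold almost surely in the following cases, with deterministic $u_0$.*

**(i) Random pulse trains of any amplitude.** *Let $I_1,\dots,I_m$ be disjoint bounded intervals. Let $P_i$ be laws with bounded support in $H^1_0(0,1)$ and $0<P_i(\{0\})<1$. For $\epsilon=1/k$ put $\psi^\epsilon(x,0)=\sum_jq_j(x/\epsilon-j)$. The $q_j$ are independent, have law $P_i$ if $\epsilon j\in I_i$, and vanish otherwise.*

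**(ii) Multisolitons with a prescribed profile.** *Let $u_0\,d\lambda\,dx$ have compact support in $\mathbb C^+\times\mathbb R$ and mass $m_0>0$. Assume that $Gu_0\le\eta$, that $u_0$ is uncondensed, and that the $z$-marginal gives each disc of radius $r$ mass at most $Cr^\delta$, with $\delta>0$. Sample $(z_j,x_j)$ independently from $u_0\,d\lambda\,dx/m_0$, and put*
$$L_0(z,x)=\eta x-\tfrac12\int\operatorname{sgn}(x-y)\,Gu_0(z,y)\,dy.$$
*For $\epsilon=m_0/k$, let $\psi^\epsilon$ be the $k$-soliton solution with eigenvalues $z_1,\dots,z_k$ whose Jost solutions satisfy $\phi_-(z_j)=\beta_j\phi_+(z_j)$. Here $|\beta_j|=e^{2L_0(z_j,x_j)/\epsilon}$, and the phases are arbitrary. Its initial density of states is $u_0$.*

### Results for KdV

Let $q^\epsilon$ be smooth real solutions of $q_t-6qq_x+\epsilon^2q_{xxx}=0$, not necessarily decaying, with
$$|q|+|\epsilon q_x|+|\epsilon^2q_{xx}|\le K\quad\text{on }\mathbb R^2.\tag{7}$$
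Now let $\mu^\epsilon_{I,t}$ be $\epsilon$ times the counting measure of the Dirichlet eigenvalues of $-\epsilon^2\partial_x^2+q$ on $I$. Write the energy as $E=z^2$, and put $\theta=zx+4z^3t$. Call a function of $E\in\mathbb C$ *normalized at $(x,t)$* if it has polynomial growth and equals $\operatorname{Im}\theta+o(1)$ along every non-real ray.

**Theorem 3.** *Suppose $\mu^\epsilon_{I,0}$ converges vaguely to some $\mu_I$ for every $I$. Let $\ell_y$ be the function normalized at $(y,0)$ with $\Delta\ell_y=2\pi\mu_{[0,y]}$, or $-2\pi\mu_{[y,0]}$ if $y<0$.*

**(a)** *There is a unique $\Lambda(\cdot,x,t)\in H^1_{\rm loc}(\mathbb C)$, normalized at $(x,t)$, such that $|\Lambda-\ell_y|$ is subharmonic for every $y$. For all $t$,*
$$\mu^\epsilon_{[x_1,x_2],t}\to\tfrac1{2\pi}\Delta\big(\Lambda(\cdot,x_2,t)-\Lambda(\cdot,x_1,t)\big).$$

**(b)** *Suppose that $\ell_y=0$ on $[0,\infty)$ (no radiation), and that on $E<0$ the $\mu_I$ have an uncondensed density $u_0(z,x)$. Suppose also that $\ell_y(E)\to\pm\infty$ as $y\to\pm\infty$ for quasi-every $E<0$, which is automatic if $\iint\eta u_0\,d\lambda\,dx<\infty$. Then on $E<0$ the limits in (a) have a density $u$, which is a weak solution of (1) with $s_0=4\eta^2$ and bounded velocity.*

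**(c)** *Multisolitons with eigenvalues in a fixed bounded set satisfy (7) and the no-radiation condition. They realize every $u_0$ as in Theorem 2(ii) with $\lambda$ on $i\mathbb R_+$.*

**Scope.** We obtain neither convergence rates nor the microscopic statistics of the field. For general KdV solutions, (7) is an assumption. For NLS, condensates cannot simply be admitted: the data $\operatorname{sech}x$ give a condensate on $i\mathbb R_+$, where $s_0=0$, yet the solution self-focuses [KMM].

### The idea

The growth rate of the transfer matrix between space-time points $p,p'$ is subharmonic in $z$. We show that it tends to $|\Lambda(z,p)-\Lambda(z,p')|$. Hence the Laplacian of $\Lambda(p)-\Lambda(p')$ has the sign of $\Lambda(p)-\Lambda(p')$. That Laplacian counts eigenvalues, so eigenvalues cannot cross level curves of $\Lambda$. This is (1).

Several ingredients are borrowed. The spatial relation between growth rates and eigenvalues is the Thouless formula [CrS, KM]. The use of Green potentials follows [KT]. Equation (6) is the analogue of the fixed-point form of generalized hydrodynamics in [DSY, HD]. Locating quasiparticles by Lax eigenfunctions follows [Ag].

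## 2. Two lemmas from potential theory

We use [AG] for standard potential theory; "q.e." means outside a polar set.

Let $\mathcal D$ be the class of locally bounded real functions whose Laplacian is a Radon measure. If $f\in\mathcal D$, then $f\in H^1_{\rm loc}$: mollify and test $\Delta f$ against $\chi^2f$. Consequently $|\Delta f|$ charges no polar set, and
$$\int w\,d\Delta f=-\int\nabla f\cdot\nabla w$$
for bounded, compactly supported $w\in H^1$ [BB]. Functions are represented q.e. by the limits of their disc averages.

The first lemma is a form of Kato's inequality; compare [BP].

**Lemma 1.** *(i) If $f\in\mathcal D$, then $\Delta f^+=1_{\{f>0\}}\Delta f+\nu$, where $\nu\ge0$ is carried by $\{f=0\}$.*

*(ii) If $f\in H^1_{\rm loc}$ and $|f|$ is subharmonic, then so are $f^+$ and $f^-$.*

*Proof.* Let $\chi\ge0$ be a test function and $w_k=\chi\min(kf^+,1)$. Dropping the nonpositive term $-k\int_{0<f<1/k}\chi|\nabla f|^2$ gives
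$$\limsup_k\Big(-\int\nabla f^+\cdot\nabla w_k\Big)\le\langle\Delta f^+,\chi\rangle.$$
On the left we may replace $f^+$ by $|f|$ or by $f$. The first choice proves (ii). The second shows that $\nu\ge0$, so $f^+\in\mathcal D$. Finally, integration by parts gives $\int\chi f^+d\Delta f^+=\int\chi f^+d\Delta f$ and $\int\chi f^-d\Delta f^+=0$. Hence $\int\chi|f|\,d\nu=0$. ∎

Put $\mathcal M_R(f)=\frac{4R}\pi\int_0^\pi f(Re^{i\vartheta})\sin\vartheta\,d\vartheta$. Expanding $g$ in a sine series gives
$$\mathcal M_R(G\mu)=4\int\operatorname{Im}w\,\min(1,R^2/|w|^2)\,d\mu(w).\tag{8}$$
By the Riesz representation, $\mathcal M_R(f)$ is nondecreasing in $R$ for every superharmonic $f\ge0$.

Let $\mathcal S$ be the class of nonnegative subharmonic functions on $\mathbb C^+$ that tend to $0$ at every real point.

**Lemma 2.** *Let $A\ge0$ satisfy $\mathcal M_R(A)\le M$ for a.e. $R$.*

*(i) If $w\in\mathcal S$, then $\int_{|z|\le R}\eta\,d\Delta w\le\frac CR\int_R^{2R}\mathcal M_r(w)\,dr$.*

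*(ii) If $w\in\mathcal S$ and $w\le C(1+A+|z|A)$ a.e., then $w=0$.*

*(iii) Suppose $\Delta f=-2\pi\nu$ with $G|\nu|\not\equiv\infty$. If $f\to0$ at real points and $|f|\le C(1+A)$, then $f=G\nu$.*

*Proof.* (i) Extended by zero, $w$ is subharmonic on $\mathbb C$. Test $\Delta w$ against $\eta\chi(|z|/R)$, where $\chi\ge0$ equals $1$ on $[0,1]$ and $0$ beyond $2$. The Laplacian of this test function is $O(|\eta|/R^2)$ and is supported in $R\le|z|\le2R$.

(ii) The Poisson formula for a half-disc gives $w(z)\le C\eta R^{-2}\mathcal M_R(w)$ for $R>2|z|$. By assumption, $\mathcal M_R(w)=O(R)$ for a.e. large $R$.

(iii) The function $h=f-G\nu$ is harmonic. The subharmonic function $(|h|-G|\nu|)^+$ is at most $|f|$, so it vanishes by (ii). Thus $|h|$ is dominated by a Green potential, and $h=0$. ∎

## 3. Proof of Theorem 1(a)

### Transfer matrices

Let $T$ be the transfer matrix across $I$ at time $t$, and put $d^\epsilon_{I,t}=\epsilon\log\|T\|$. The eigenvalues defining $\mu^\epsilon_{I,t}$ are the zeros of
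$$T_{21}+e^{i\alpha}T_{22}-e^{i\beta}(T_{11}+e^{i\alpha}T_{12}).$$
By Jensen's formula, applied twice, the mean over $\alpha,\beta$ of its log modulus is $\log\|T\|+O(1)$, with an absolute constant. Hence
$$2\pi\mu^\epsilon_{I,t}=\Delta\big(d^\epsilon_{I,t}+O(\epsilon)\big).\tag{9}$$

The matrix $T$ depends continuously on $\psi\in L^2$, and (3) is globally well-posed in $L^2$ [Ts]. We may therefore replace each $\psi^\epsilon$ by a Schwartz solution so close to it for $|t|\le1/\epsilon$ that neither hypotheses nor conclusions change. We do so.

For $p,p'\in\mathbb R^2$, let $T(z;p,p')\in SL_2(\mathbb C)$ map $\phi(p')$ to $\phi(p)$ for solutions of (4). Put
$$d^\epsilon(p,p')=\epsilon\log\|T(z;p,p')\|.$$
This is subharmonic in $z$. Since $\|T^{-1}\|=\|T\|$, it is a pseudometric in $(p,p')$.

For a solution $\phi\neq0$, put $b=\epsilon\log|\phi|$ and $r=|\phi_2|/|\phi|$. Only the Hermitian parts of the matrices in (4) affect $b$, and we find
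$$b_x=\eta(1-2r^2),\qquad |b_t-4\xi b_x|\le4\eta|\psi|r.\tag{10}$$
Consequently, for $t<t'$,
$$d^\epsilon_{I,t}\le\eta|I|,\qquad d^\epsilon((x,t),(x,t'))\le4\eta\int_t^{t'}(|\xi|+|\psi(x,\tau)|)\,d\tau.\tag{11}$$
Average the second bound over an $x$-interval of length $t'-t$, and use the first bound and conservation of mass. This gives
$$d^\epsilon(p,p')\le C\eta(1+|z|)\big(|p-p'|+|p-p'|^{1/2}\big).\tag{12}$$

### Jost solutions

Let $\phi_\pm$ solve (4), with $\phi_-\sim e^{-i\theta/\epsilon}(1,0)^T$ as $x\to-\infty$ and $\phi_+\sim e^{i\theta/\epsilon}(0,1)^T$ as $x\to+\infty$. They are holomorphic in $\mathbb C^+$, and $a(z)=\det(\phi_-,\phi_+)$ does not depend on $p$. Put
$$b^\epsilon_\pm=\epsilon\log|\phi_\pm|,\qquad f^\epsilon_\pm=\mp\operatorname{Im}\theta-b^\epsilon_\pm,\qquad A^\epsilon=-\epsilon\log|a|.$$
The functions $f_\pm^\epsilon$ and $A^\epsilon$ are superharmonic in $z$. By (10), $f^\epsilon_-$ increases from $0$ and $f^\epsilon_+$ decreases to $0$ as $x$ increases. Since $|a|\le|\phi_-||\phi_+|$,
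$$f^\epsilon_\pm\ge0,\qquad f^\epsilon_-+f^\epsilon_+\le A^\epsilon.\tag{13}$$

The standard expansion $\log a=\|\psi\|_2^2/(2i\epsilon z)+O(|z|^{-2})$ [FT] and the monotonicity of $\mathcal M_R$ give
$$\mathcal M_R(A^\epsilon)\le\|\psi\|_2^2\qquad\text{for all }R.\tag{14}$$
By approximation and Fatou's lemma, (14) holds for every potential in $L^1\cap L^2$.

### Step 1: compactness

By (12)–(14) and compactness of subharmonic functions, every subsequence has a further subsequence along which $A^\epsilon$, $b_\pm^\epsilon(p)$ and $d^\epsilon(p,p')$ converge for all $p,p'$. The convergence holds in $L^1_{\rm loc}(\mathbb C^+)$, and pointwise off a single null set of $z$. We denote limits by dropping $\epsilon$. The limit $A$ satisfies the hypothesis of Lemma 2.

Put
$$L=\tfrac12(b_--b_+),\qquad H=\tfrac12(A-f_--f_+).$$
Then $0\le H\le A/2$ and $|L-\operatorname{Im}\theta|\le A/2$. For a.e. $z$ and all $p,p'$,
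$$|H(p)-H(p')|\ \le\ d(p,p')-|L(p)-L(p')|\ \le\ H(p)+H(p'),\tag{15}$$
*with equality on the right if $L(p)\ne L(p')$.*

The left inequality restates $d\ge|b_\pm(p)-b_\pm(p')|$. For the right one, use
$$T(p,p')Y=a^{-1}\big[\phi_-(p)\det(Y,\phi_+(p'))+\phi_+(p)\det(\phi_-(p'),Y)\big].$$
The two rank-one terms have growth rates $H(p)+H(p')\pm(L(p)-L(p'))$. When these differ, the larger one is the growth rate of the sum.

### Step 2: the initial line

By (9), $\Delta d_{I,0}=2\pi(\int_Iu_0\,dx)\lambda$. By (11) and (13),
$$0\le\eta|I|-d_{I,0}\le\min(\eta|I|,A).$$
Lemma 2(iii), applied to this nonnegative superharmonic function, gives
$$d_{[x_1,x_2],0}=\ell(z,x_2)-\ell(z,x_1).\tag{16}$$
So $\ell(z,\cdot)$ is nondecreasing and Lipschitz, and $Gu_0\le\eta$.

Put $\bar u=\int_{\mathbb R}u_0\,dx$. Then $G\bar u\le A$, so $4\int\eta\bar u\,d\lambda\le M$ by (8). Also $\ell(z,\cdot)$ maps onto $\mathbb R$ whenever $G\bar u(z)<\infty$, hence for q.e. $z$. We restrict $\lambda$ to $\{\bar u>0\}$. It then charges no polar set, because $d_{I,0}\in\mathcal D$.

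For a.e. $z$ we have $L(x,0)\to\pm\infty$ as $x\to\pm\infty$. Given $x$, choose $x_1<x<x_2$ with $L(x_1,0)<L(x,0)<L(x_2,0)$. By the equality case of (15) and by (16),
$$2H(x,0)=d_{[x_1,x],0}+d_{[x,x_2],0}-d_{[x_1,x_2],0}=0.$$
Now (15) and (16) show that $|L(x_2,0)-L(x_1,0)|$ is additive over intervals. So $L(\cdot,0)$ is monotone, and necessarily nondecreasing. Let $o=(0,0)$ and define
$$\Lambda(z,p)=L(z,p)-L(z,o).$$
We have shown that $\Lambda(z,y,0)=\ell(z,y)$. Write $\ell_y=\ell(\cdot,y)$.

So far we have not used that $u_0$ is uncondensed. That hypothesis says that, for $\lambda$-a.e. $z$, the measure $u_0\,dx$ is absolutely continuous with respect to $\partial_x\ell\,dx$. The image of the latter under $\ell$ is Lebesgue measure. Hence (5) defines a nondecreasing, *absolutely continuous* function $N(z,\cdot)$ on $\mathbb R$, with $|N|\le\bar u$. Call its derivative $\rho(z,\cdot)$. Then
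$$\Delta\ell_y=2\pi N(\cdot,\ell_y)\lambda.$$

### Step 3: the key inequality

Fix any $p\in\mathbb R^2$, and write $H=H(\cdot,p)$ and $\Lambda=\Lambda(\cdot,p)$. Since $H$ vanishes on the initial line, (15) gives
$$H+|\Lambda-\ell_y|=d(p,(y,0))\qquad\text{for every }y.$$
Taking $y=0$ shows that $H,\Lambda\in\mathcal D$ and, by (12), that both tend to $0$ at the real axis. The right side is subharmonic for every $y$. By Lemma 1(i),
$$\Delta H\pm\big(\Delta\Lambda-2\pi N(\cdot,\ell_y)\lambda\big)\ge0\quad\text{on }\{\pm(\Lambda-\ell_y)>0\}.$$

Take densities with respect to $\lambda+|\Delta H|+|\Delta\Lambda|$, a measure that charges no polar set. At almost every $z$ for this measure, the inequalities hold for all rational $y$, and $\ell(z,\cdot)$ is onto. Choose rational $y$ so that $\ell(z,y)$ tends to $\Lambda(z)$, first from below and then from above. By continuity of $N(z,\cdot)$,
$$\Delta H\ \ge\ \big|\Delta\Lambda-2\pi N(\cdot,\Lambda)\lambda\big|.\tag{17}$$

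Thus $H\in\mathcal S$. Since $H\le A/2$, Lemma 2(ii) gives $H=0$. Then (17) forces
$$\Delta\Lambda=2\pi N(\cdot,\Lambda)\lambda,$$
and Lemma 2(iii), applied to $\operatorname{Im}\theta-\Lambda$, gives (6). As $p$ was arbitrary, we also obtain
$$d(p,p')=|\Lambda(p)-\Lambda(p')|,\qquad \Lambda(p)=\operatorname{Im}\theta+f_-(o)-f_-(p).\tag{18}$$

### Step 4: identification of the limit

Let $F$ be the difference of two locally bounded solutions of (6). Since $N$ is nondecreasing, $\operatorname{sgn}(F)\Delta F\ge0$. By Lemma 1(i), $|F|$ is subharmonic. It is dominated by the potential $2G\bar u$, so $F=0$. Therefore $\Lambda$ does not depend on the subsequence, and $d^\epsilon\to d$ in $L^1_{\rm loc}$ along the whole sequence.

By (18) and Lemma 1(ii),
$$(\Lambda(p)-\Lambda(p'))^+\in\mathcal S\qquad\text{for all }p,p'.\tag{19}$$
Every point is a Lebesgue point of a locally bounded subharmonic function. So $\Lambda(z,p)$ is defined for every $z$, and (12) and the first identity in (18) hold for every $z$. Equation (6) holds for all $p$ at every $z$ with $G\bar u(z)<\infty$.

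For $x<x'$, (18) gives $(\Lambda(x,t)-\Lambda(x',t))^+\le A$. This function therefore vanishes by Lemma 2(ii). So $\Lambda$ is nondecreasing and Lipschitz in $x$. It follows that $n:=N(z,\Lambda)$ is continuous in $(x,t)$ and absolutely continuous in $x$. By the chain rule, (6) and Tonelli's theorem,
$$u:=n_x=\rho(z,\Lambda)\Lambda_x,\qquad\Lambda_x=\eta-Gu,\qquad\int_{\mathbb R} u\,dx=\bar u.\tag{20}$$

Finally, $\Delta d_{I,t}=2\pi(\int_Iu\,dx)\lambda$. By (9), $u$ is the density of states at time $t$. By (20), it is uncondensed. ∎

## 4. Proof of Theorem 1(b)–(e)

### (b) The kinetic equation

By (11) and Minkowski's inequality,
$$\|\Lambda(z,\cdot,t)-\Lambda(z,\cdot,t')\|_{L^2(I)}\le C_I\,\eta(1+|z|)|t-t'|.\tag{21}$$
This holds for a.e. $z$, and then for all $z$ by disc averaging. So $\Lambda(z,\cdot,\cdot)\in H^1_{\rm loc}(\mathbb R^2)$. Put $v=-\rho(z,\Lambda)\Lambda_t$.

By (10), $\partial_xf_-^\epsilon=2\eta r^2$ and $|\partial_tf_-^\epsilon|\le5|z|\,\partial_xf_-^\epsilon+2|\psi|^2$. Hence, for a.e. $z$,
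$$\int_{\mathbb R}|f_-(x+h,t+\tau)-f_-(x,t)|\,dx\le|h|A+|\tau|(5|z|A+2M).\tag{22}$$

*The flux is integrable.* Fix $R,t,\tau$ and put
$$F^x=\Lambda(\cdot,x,t+\tau)-\Lambda(\cdot,x+8R|\tau|,t).$$
For $|z|\le2R$, the contribution of $\operatorname{Im}\theta$ to $F^x$ is nonpositive. There (18) and (22) give
$$\int(F^x)^+dx\le|\tau|(18RA+2M).$$
By Lemma 1(i) and monotonicity of $N$,
$$\Delta(F^x)^+\ge2\pi\big(n(x,t+\tau)-n(x+8R|\tau|,t)\big)^+\lambda.$$
Apply Lemma 2(i) and integrate in $x$. The spatial shift can be removed using $\int(n(x+h,t)-n(x,t))\,dx=h\bar u$. Exchanging the two times controls the negative part. The result is
$$\int_{\mathbb R}\int_{|z|\le R}\eta\,|n(x,t+\tau)-n(x,t)|\,d\lambda\,dx\le CMR|\tau|.$$

The pointwise chain rule $n_t=-v$ holds a.e. where $\Lambda_t\ne0$, and $v=0$ elsewhere. Fatou's lemma and summation over dyadic $R$ give
$$\int_{-t_0}^{t_0}\!\int_{\mathbb R}\int\frac{\eta\,|v|}{1+|z|^2}\,d\lambda\,dx\,dt<\infty\qquad\text{for all }t_0.$$
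Since $\rho(z,\Lambda)\Lambda_t$ is locally integrable, the change of variables theorem [SV] gives $n_t=-v$ in distributions, for $\lambda$-a.e. $z$. Thus $u_t+v_x=0$.

The same bound shows that $G|v|$ is locally integrable in $(x,t)$ for q.e. $z$. We may therefore differentiate (6):
$$-\Lambda_t=\eta s_0-Gv.\tag{23}$$

*The flux vanishes where the density does.* For a rectangle $Q\subset\mathbb R^2$, put
$$W(z)=\int_{Q\cap\{\Lambda_x=0\}}|\Lambda_t|\,dx\,dt
=\lim_{c\to\infty}\lim_{\tau\downarrow0}\sum_\pm\frac1\tau\int_Q\big(\Lambda(x,t\pm\tau)-\Lambda(x+c\tau,t)\big)^+dx\,dt.$$
The approximants satisfy the sub-mean inequality in $z$ by (19). They are bounded by $C_Q\eta(1+|z|)$, by (21) and monotonicity in $x$. So $W$ satisfies the sub-mean inequality on every disc. It is therefore dominated everywhere by an element of $\mathcal S$ that equals it a.e.

On $\{\Lambda_x=0\}$ we have $\partial_xf_-=\eta$, so $|\Lambda_t|\le4|\xi|\partial_xf_-+|\partial_tf_-|$. By (22), $W\le C_Q(1+|z|A)$ a.e. Lemma 2(ii) gives $W\equiv0$.

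Set $s=-\Lambda_t/\Lambda_x$ where $\Lambda_x>0$, and $s=0$ elsewhere. Then $\Lambda_t=-s\Lambda_x$ and $v=su$ a.e. Equations (20) and (23) give
$$s(\eta-Gu)=\eta s_0-G(su),$$
which is the second equation in (1). They also give (2), with $\sigma=1/\rho(z,\Lambda)$. ∎

### (c) Finite speed and uniqueness

Let $\lambda$ be supported in $|z|\le\kappa$. For $c,\tau>0$ write
$$F=\Lambda(x+c\tau,t\pm\tau)-\Lambda(x,t)=P-Gj,$$
where $P$ and $j$ are the corresponding increments of $\operatorname{Im}\theta$ and $n$. For $R\ge2\kappa$ put
$$m=\int\eta|j|\,d\lambda,\qquad\Pi=\sup_{|z|=R}|P|/\eta.$$
Since $g(z,w)\le2\eta\operatorname{Im}w/|z-w|^2$, we have $|Gj|\le8m\eta/R^2$ on $|z|=R$. As $|F|\in\mathcal S$, the maximum principle gives $|F|\le(\Pi+8m/R^2)\eta$ in the half-disc.

Also $\Delta|F|\ge2\pi|j|\lambda$, so Lemma 2(i) gives $m\le C\kappa^2(\Pi+8m/R^2)$. Fix $R$, depending only on $\kappa$, so large that this implies $8m/R^2\le\Pi/2$.

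Let $c_0=\sup_{|z|=R}|\partial_t\operatorname{Im}\theta|/\eta$ and $c=3c_0$. On $|z|=R$ we have $2c_0\tau\le P/\eta\le4c_0\tau$, so $F\ge0$ there. By (19) and the maximum principle, $F\ge0$ in the half-disc. Hence $|\Lambda_t|\le c\Lambda_x$ there, and $|s|\le c$.

Now let $(\tilde u,\tilde s)$ be a weak solution with data $u_0$ and bounded $\tilde s$. Then $\int\tilde u\,dx=\bar u$ at all times. Put
$$\tilde n=\int_{-\infty}^x\tilde u\,dy-\int_{-\infty}^0u_0\,dy,\qquad\tilde\Lambda=\operatorname{Im}\theta-G\tilde n.$$
Then $\tilde\Lambda=\ell$ at $t=0$, and
$$\tilde\Lambda_x=\eta-G\tilde u\in[0,\eta],\qquad\tilde\Lambda_t=-\eta s_0+G(\tilde s\tilde u).$$
So $\tilde\Lambda$ is Lipschitz in $(x,t)$ and locally bounded in $z$. The second equation in (1) says that $\tilde u(\tilde\Lambda_t+\tilde s\tilde\Lambda_x)=0$.

Testing the continuity equation with $\chi(\tilde\Lambda)$, $\chi\in C_c^\infty$, shows that the image of $\tilde u\,dx$ under $\tilde\Lambda$ does not depend on $t$. It therefore equals the atomless measure $dN$. Since $\tilde\Lambda$ is monotone in $x$, this gives $\tilde n=N(z,\tilde\Lambda)$. So $\tilde\Lambda$ solves (6), and $\tilde u=u$. ∎

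### (d) The intensity

For an interval $J$, let $a_J$ and $A^\epsilon_J$ correspond to the potential $\psi^\epsilon(\cdot,t)1_J$. For bounded $J$ we have $T_{11}=e^{-iz|J|/\epsilon}a_J$, so $A_J^\epsilon\ge\eta|J|-d^\epsilon_{J,t}$. The right side tends to $G\int_Ju\,dx$. By (8), (14) and Fatou's lemma,
$$\liminf\int_J|\psi^\epsilon|^2dx\ge4\int_J\int\eta u\,d\lambda\,dx.$$
The total masses of both sides are conserved, and by hypothesis they agree in the limit. Weak convergence follows.

For the sufficient condition, work at $t=0$ along a subsequence as in Step 1, with $\|\psi^\epsilon\|_2\to m$. We must show that $m^2\le4\int\eta\bar u\,d\lambda$.

For $\phi=\phi_-$, the function $S=\phi_1\bar\phi_2/|\phi|^2$ satisfies $|S|\le r$ and
$$\epsilon S_x=-2\big(i\xi+\eta(1-2r^2)\big)S-(1-2r^2)\psi.$$
Multiply by $\bar\psi$ and integrate by parts:
$$\|\psi\|_2^2\le\big(2|z|\|\psi\|_2+2\|\psi\|_4^2+\|\epsilon\psi_x\|_2\big)\|r\|_2.$$
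Since $2\eta\|r\|_2^2\le A^\epsilon$, we get $A\ge2\eta m^4/(2|z|m+C)^2$. Hence $\lim_R\mathcal M_R(A)\ge m^2$.

On the other hand, $H=0$ gives, for every $X>0$,
$$A=f_-(-X,0)+G\!\int_{-X}^Xu_0\,dx+f_+(X,0).$$
Bounding the Jost solutions below by one component gives $f_-^\epsilon(-X,0)\le A^\epsilon_{(-\infty,-X]}$ and $f_+^\epsilon(X,0)\le A^\epsilon_{[X,\infty)}$. By (8) and (14),
$$m^2\le4\int\eta\bar u\,d\lambda+\limsup\int_{|x|>X}|\psi^\epsilon|^2dx.$$
Let $X\to\infty$ and use tightness. ∎

### (e) Trajectories

The quantity in question is bounded in modulus by $d^\epsilon((x,t),(y,0))$ at $z_\epsilon$. By the sub-mean inequality and $L^1_{\rm loc}$ convergence, its upper limit is at most $d((x,t),(y,0))$ at $z$. This is $0$ by (18). ∎

## 5. Proof of Theorem 2

### (i) Pulse trains

We use Furstenberg's theorem and the large deviation estimate for matrix coefficients [BQ, Ch. 14]. Suppose a compactly supported law on $SL_2(\mathbb C)$ generates an unbounded semigroup preserving no finite set of lines. Then its Lyapunov exponent $\gamma$ is positive, and for each $\delta>0$ the product $T_k$ of $k$ independent samples satisfies
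$$\mathbb P\big(\big|\log|\langle Y',T_kY\rangle|-k\gamma\big|>\delta k\big)\le Ce^{-ck},$$
uniformly in unit vectors $Y,Y'$.

Let $\gamma_i(z)\in[0,\eta]$ be the exponent of the one-cell transfer matrix under $P_i$. It is subharmonic, being the decreasing limit of $2^{-k}\mathbb E\log\|T_{2^k}\|$.

The empty cell has matrix $\operatorname{diag}(e^{-iz},e^{iz})$. Its powers are unbounded, and its finite invariant sets of lines consist of coordinate axes. For $q\ne0$ in the support of $P_i$, no entry of the cell matrix vanishes identically in $z$. For the diagonal entries this follows from $a\to1$ at infinity and Schwarz symmetry. If an off-diagonal entry vanished, $a$ would be zero-free and unimodular on $\mathbb R$, and the trace formula would give $q=0$. So the quoted theorem applies outside a discrete set of $z$.

For any matrices $B,B'$ there are unit vectors $Y,Y'$, depending only on them, with
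$$\|B'T_kB\|\ge\|B'\|\,\|B\|\,|\langle Y',T_kY\rangle|.$$
Apply this to each random block of an interval $I$ in turn, using independence. With submultiplicativity, Borel–Cantelli and Fubini, it shows that almost surely, for a.e. $z$ and all rational $I$,
$$d^\epsilon_{I,0}\to\sum_i|I\cap I_i|\,\gamma_i+\Big|I\setminus\bigcup_iI_i\Big|\,\eta.$$
By (11), the convergence holds for all $I$, and in $L^1_{\rm loc}$.

By (9), the density of states exists, with $\lambda=\sum_i\Delta\gamma_i$ and $u_0\lambda=\Delta\gamma_i/2\pi$ on $I_i$. By (16), $\eta-Gu_0=\gamma_i$ on $I_i$. This is positive off a discrete set, which is $\lambda$-null. So $u_0$ is uncondensed. The sufficient conditions in (d) are immediate. ∎

### (ii) Multisolitons

Here $a$ is a Blaschke product. So almost surely $A^\epsilon\to A=G\bar u$, which is bounded, and
$$\|\psi^\epsilon\|_2^2=4\epsilon\sum_j\operatorname{Im}z_j\to4\int\eta\bar u\,d\lambda.$$

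Put $h_j=L_0(z_j,x_j)$ and $\mathcal N(z,h)=\int_{L_0(z,x)<h}u_0\,dx$. Since $\partial_xL_0=\eta-Gu_0$ and $u_0$ is uncondensed, $\mathcal N$ is continuous in $h$. The following two facts hold almost surely.

1. For each rational disc $D$ and rational $h$, the measure $\epsilon\sum_{z_j\in D,\,h_j<h}\delta_{z_j}$ tends to $1_D\mathcal N(\cdot,h)\lambda$. This is the law of large numbers.
2. As $r\to0$,
$$\omega(r):=\limsup_k\max_j\ \epsilon\sum_{i\ne j,\ |z_i-z_j|<r}\log\frac1{|z_i-z_j|}\ \longrightarrow\ 0.$$

For the second, condition on $z_j$. The summands $Y_i$ are then independent, with $\mathbb Ee^{\delta Y_i/2}\le1+Cr^{\delta/2}$. Chernoff's bound and Borel–Cantelli give the claim.

Take a subsequence as in Step 1, which used only the mass bound, and fix $p=(x,0)$. Choose unit linear functionals so that the corresponding components $F^\epsilon$ of $\phi_-$ satisfy $\epsilon\log|F^\epsilon|\to b_-$ in $L^1_{\rm loc}$. This is possible because, for a uniformly random functional, $\mathbb E\log(|\phi_-|/|F^\epsilon|)$ is an absolute constant.

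Fix a rational $h$ and a rational disc $D\Subset\mathbb C^+$ of diameter $r<1$. Let $P^\epsilon$ be the Lagrange polynomial interpolating $F^\epsilon$ at the nodes $z_j\in D$ with $h_j<h$. At these nodes, $|F^\epsilon|\le e^{2h/\epsilon}|\phi_+|$. Hartogs' lemma and Lagrange's formula give
$$\limsup\ \epsilon\log\sup_D|P^\epsilon|\le c:=2h+\max_{\bar D}b_++\omega(r).$$

Suppose $D\cap\{b_->c\}$ is nonempty. Then $\epsilon\log|F^\epsilon-P^\epsilon|$ has a subsequential limit $\tilde b$, subharmonic in $D$, with $\max(\tilde b,c)=\max(b_-,c)$. Since $F^\epsilon-P^\epsilon$ vanishes at the nodes, $\Delta\tilde b\ge2\pi\mathcal N(\cdot,h)\lambda$. Subharmonic functions that are finite and equal on a finely open set have the same Riesz measure there [Fu]. Hence
$$\Delta b_-\ge2\pi\mathcal N(\cdot,h)\lambda\quad\text{on }D\cap\{b_->c\}.$$

Because $b_+$ is upper semicontinuous and $\omega(r)\to0$, these sets cover $\{L>h\}$ as $D$ varies. Varying $h$ gives $\Delta b_-\ge2\pi\mathcal N(\cdot,L)\lambda$. The Riesz representation, and the same argument with $\phi_\pm$ exchanged, give
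$$f_-\ge G\mathcal N(\cdot,L),\qquad f_+\ge G\big(\bar u-\mathcal N(\cdot,L)\big).$$
By (13), both are equalities. So $H=0$ and
$$L=\eta x+\tfrac12G\bar u-G\mathcal N(\cdot,L).$$
The function $L_0(\cdot,x)$ solves the same equation, whose solution is unique as in Step 4. Thus $L=L_0$. By (15) and (9), the initial density of states is $u_0$. ∎

## 6. Proof of Theorem 3

The Lax pair is
$$-\epsilon^2\phi_{xx}+q\phi=E\phi,\qquad\phi_t=(2q+4E)\phi_x-q_x\phi.$$
Define $T$ and $d^\epsilon$ using the vector $(\phi,\epsilon\phi_x)$. Then $d^\epsilon(p,p')$ is subharmonic in $E\in\mathbb C$, and by (7) it is at most $C(1+|E|)^2|p-p'|$.

**Weyl solutions.** For $E\notin\mathbb R$, let $\phi_\pm$ be the solutions that decay as $x\to\pm\infty$. By (7), the time evolution preserves this decay. For potentials bounded by $K$, the Weyl functions $m_\pm=\epsilon\partial_x\phi_\pm/\phi_\pm$ lie in compact subsets of opposite open half-planes, depending only on $K$ and $E$.

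Put $\Lambda^\epsilon=\epsilon\log|\phi_-(p)/\phi_-(o)|$. It is harmonic off $\mathbb R$ and invariant under conjugation of $E$. In the uniformly nondegenerate frames $(1,m_\pm)$, the matrix $T$ is diagonal. Therefore
$$d^\epsilon(p,p')=|\Lambda^\epsilon(p)-\Lambda^\epsilon(p')|+O(\epsilon).$$

Pass to a subsequential limit $\Lambda$. Then $|\Lambda(p)-\Lambda(p')|$ is subharmonic on $\mathbb C$ and has polynomial growth. Its gradient is locally square integrable, so conjugation symmetry gives $\Lambda(\cdot,p)\in H^1_{\rm loc}(\mathbb C)$. By Lemma 1(ii), every $(\Lambda(p)-\Lambda(p'))^+$ is subharmonic. As in Step 4, $\Lambda$ is thus defined, and Lipschitz in $p$, at every $E$.

The identity
$$\epsilon\partial_x\log\big(|\operatorname{Im}m_-|\,|\phi_-|^2\big)=|\operatorname{Im}E|/|\operatorname{Im}m_-|$$
shows that $\Lambda_x\ge c(E)>0$ off $\mathbb R$. The Dirichlet eigenvalues on $[x_1,x_2]$ are the zeros of $T_{12}$. In the diagonal form of $T$ the growing term dominates, so
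$$\epsilon\log|T_{12}|\to\Lambda(x_2,t)-\Lambda(x_1,t)$$
off $\mathbb R$, and hence in $L^1_{\rm loc}(\mathbb C)$. This proves the convergence in (a) along the subsequence.

**Normalization.** Put $\zeta=-iz$ and $m_-=\zeta+r$. Then $\epsilon r_x=q-2\zeta r-r^2$. If $\eta^2>K$, the disc $|r|\le K/\eta$ is forward invariant. A solution that stays in it for all $x$ corresponds to decay at $-\infty$. So $|r|\le K/\eta$. The Lax pair gives
$$\Lambda^\epsilon_x=\operatorname{Re}(\zeta+r),\qquad
\Lambda_t^\epsilon=\operatorname{Re}(-4\zeta^3+2\zeta r^2+2qr)+\epsilon\partial_x\operatorname{Re}(2\zeta r-q).$$
The last term tends to $0$ in distributions. Thus $\Lambda=\operatorname{Im}\theta+O(|p|/|z|)$ along non-real rays.

In particular, $\ell_y$ exists and equals $\Lambda(\cdot,y,0)$. It is unique because a harmonic polynomial that tends to $0$ along these rays vanishes.

**Uniqueness.** Let $F$ and $\tilde F$ both have the properties in (a). Since $\ell_0=0$, Lemma 1(ii) puts them in $\mathcal D$. The subharmonic functions $(F-\ell_y)^+$ decrease as $y\to\infty$, with limit $0$ off $\mathbb R$. The limit is subharmonic, so it is $0$ everywhere. Thus $F\le\sup_y\ell_y$. Likewise $\tilde F\ge\inf_y\ell_y$.

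By continuity in $y$, the set $\{F>\tilde F\}$ is therefore covered by the sets $\{F>\ell_y>\tilde F\}$ with $y$ rational. On each of these, Lemma 1(i) gives
$$\Delta F\ge\Delta\ell_y\ge\Delta\tilde F.$$
So $(F-\tilde F)^+$ is subharmonic on $\mathbb C$. It has polynomial growth and tends to $0$ along non-real rays. By the Phragmén–Lindelöf theorem in narrow sectors it is bounded, hence zero. Exchanging $F$ and $\tilde F$ proves uniqueness, and with it convergence of the whole sequence. This proves (a).

**Proof of (b).** We have $\Lambda^+\le(\Lambda-\ell_y)^++\ell_y$ for $y>0$. Letting $y\to\infty$ shows that $\Lambda^+=0$ on $[0,\infty)$, and similarly $\Lambda^-=0$ there. By upper semicontinuity, (19) holds in the variable $z\in\mathbb C^+$. We may take $\lambda$ to be supported in $|z|\le\sqrt K$.

Suppose $\Lambda(\cdot,p)$ is harmonic for $|z|>\sqrt K$. Reflection in the real axis and the normalization show that $\operatorname{Im}\theta-\Lambda$ is bounded. Lemma 2(i), applied to $\Lambda^\pm$, gives $\int\eta\,d|\Delta\Lambda|<\infty$. So Lemma 2(iii) represents $\operatorname{Im}\theta-\Lambda$ as a Green potential.

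At $t=0$ this shows that $\ell_y$ is given by (5). The argument of Step 3, now with $H=0$, gives $\Delta\Lambda=2\pi N(\cdot,\Lambda)\lambda$ at every $p$. The representation therefore applies at every $p$ and yields (6).

The finite speed argument in Section 4(c) used only (6), (19) and the bounded support of $\lambda$. It gives $|\Lambda_t|\le c\Lambda_x$ on that support. Hence $u=\rho(z,\Lambda)\Lambda_x$ and $v=-\rho(z,\Lambda)\Lambda_t$ satisfy $|v|\le cu$. Since $G\int_Iu\,dx\le\eta|I|$, all integrals needed to differentiate $n$ and (6) converge. We obtain
$$u_t+v_x=0,\qquad\Lambda_x=\eta-Gu,\qquad-\Lambda_t=\eta s_0-Gv,$$
which give (1) as before.

**Proof of (c).** In unscaled variables, a multisoliton potential with spectrum in $[-\kappa^2,\infty)$ is holomorphic in $|\operatorname{Im}x|<1/\kappa$ and bounded there by $2\kappa^2(1-\kappa|\operatorname{Im}x|)^{-2}$ [Ma]. This gives (7).

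The Jost solutions have the classical form
$$\phi_\pm=e^{\pm i\theta/\epsilon}\prod_j\frac{z\pm i\nu_j}{z+i\kappa_j},$$
where the $-\kappa_j^2$ are the eigenvalues and the $\nu_j(x,t)$ are real, with $|\nu_j|\le\kappa_j$ by interlacing. In particular $f^\epsilon_\pm\ge0$.

For real $z\ne0$, the solutions $\phi_-$ and $\bar\phi_-$ are bounded by $1$, and their Wronskian has modulus $2|z|$. The equation then bounds $\epsilon\partial_x\phi_-$, so spatial transfer matrices are bounded uniformly in $\epsilon$. An $L^1_{\rm loc}$ limit of subharmonic functions equals their upper limit q.e. Hence $|\ell_y|=0$ q.e. on $(0,\infty)$. It vanishes on all of $[0,\infty)$ because a half-line is non-thin at each of its points.

Finally, $|\phi_-\phi_+|$ is comparable to $|a|$ for non-real $E$, so $f_-+f_+=A$ in the limit. Thus (13) holds in the limit, and the proof of Theorem 2(ii) applies with $F^\epsilon=\phi_-$. It gives $\Lambda(z,y,0)=L_0(z,y)-L_0(z,0)$, so the initial density of states is $u_0$. ∎

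## References

- [Ag] A. Aggarwal, *Asymptotic scattering relation for the Toda lattice*, arXiv:2503.08018; *Effective velocities in the Toda lattice*, arXiv:2503.11407.
- [AN] A. Aggarwal, M. Nicoletti, *Hydrodynamic limit of the Toda lattice*, arXiv:2611.23805.
- [AG] D. Armitage, S. Gardiner, *Classical Potential Theory*, Springer, 2001.
- [BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.
- [BDS] C. Boldrighini, R. Dobrushin, Yu. Sukhov, *One-dimensional hard rod caricature of hydrodynamics*, J. Stat. Phys. 31 (1983).
- [BB] H. Brezis, F. Browder, *A property of Sobolev spaces*, Comm. PDE 4 (1979).
- [BP] H. Brezis, A. Ponce, *Kato's inequality when Δu is a measure*, C. R. Math. 338 (2004).
- [CrS] W. Craig, B. Simon, *Subharmonicity of the Lyaponov index*, Duke Math. J. 50 (1983).
- [CS] D. Croydon, M. Sasada, *Generalized hydrodynamic limit for the box-ball system*, Comm. Math. Phys. 383 (2021).
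- [D] B. Doyon, *Where solitons are in a KdV soliton gas*, arXiv:2605.18093.
- [DSY] B. Doyon, H. Spohn, T. Yoshimura, *A geometric viewpoint on generalized hydrodynamics*, Nucl. Phys. B 926 (2018).
- [E] G. El, *The thermodynamic limit of the Whitham equations*, Phys. Lett. A 311 (2003).
- [EK] G. El, A. Kamchatnov, *Kinetic equation for a dense soliton gas*, Phys. Rev. Lett. 95 (2005).
- [ET] G. El, A. Tovbis, *Spectral theory of soliton and breather gases for the focusing nonlinear Schrödinger equation*, Phys. Rev. E 101 (2020).
- [FT] L. Faddeev, L. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987.
- [Fu] B. Fuglede, *Some properties of the Riesz charge associated with a δ-subharmonic function*, Potential Anal. 1 (1992).
- [GGJM] M. Girotti, T. Grava, R. Jenkins, K. McLaughlin, *Rigorous asymptotics of a KdV soliton gas*, Comm. Math. Phys. 384 (2021).
- [GGJMM] The same authors and A. Minakov, *Soliton versus the gas*, Comm. Pure Appl. Math. 76 (2023).
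- [HD] F. Hübner, B. Doyon, *Existence and uniqueness of solutions to the generalized hydrodynamics equation*, arXiv:2411.04922.
- [KMM] S. Kamvissis, K. McLaughlin, P. Miller, *Semiclassical Soliton Ensembles for the Focusing Nonlinear Schrödinger Equation*, Princeton, 2003.
- [KM] P. Kazakopoulos, A. Moustakas, *Nonlinear Schrödinger equation with random Gaussian input*, arXiv:0706.3129.
- [KT] A. Kuijlaars, A. Tovbis, *On minimal energy solutions to certain classes of integral equations related to soliton gases for integrable systems*, arXiv:2101.03964.
- [LL] P. Lax, C. D. Levermore, *The small dispersion limit of the Korteweg–de Vries equation I–III*, Comm. Pure Appl. Math. 36 (1983).
- [Ma] V. Marchenko, *The Cauchy problem for the KdV equation with non-decreasing initial data*, in *What Is Integrability?*, Springer, 1991.
- [MP] G. Mazzuca, M. Piorkowski, *Global asymptotics of a Toda soliton condensate with random scattering data*, arXiv:2611.12748.
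- [SV] J. Serrin, D. Varberg, *A general chain rule for derivatives and the change of variables formula for the Lebesgue integral*, Amer. Math. Monthly 76 (1969).
- [Ts] Y. Tsutsumi, *L²-solutions for nonlinear Schrödinger equations and nonlinear groups*, Funkcial. Ekvac. 30 (1987).
- [Z] V. Zakharov, *Kinetic equation for solitons*, Sov. Phys. JETP 33 (1971).
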